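\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\B{\mathbb{B}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{defi}{Definition}

\title[Pseudoconvexity of hyperbolic K\"ahler manifolds]{On the pseudoconvexity of K\"ahler manifolds of bounded geometry which are hyperbolic in the sense of Gromov}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a K\"ahler manifold of bounded geometry is Stein and hyperconvex as soon as its K\"ahler form has a bounded primitive. No group action is assumed. We use this to solve the plurisubharmonic Dirichlet problem at infinity on Gromov hyperbolic K\"ahler manifolds.
\end{abstract}

\maketitle

\section{Introduction}
Strict pseudoconvexity makes a domain negatively curved at large scale. Z.~Balogh and M.~Bonk \cite{BB} proved that the Kobayashi metric of a strictly pseudoconvex domain in $\C^n$ is Gromov hyperbolic, and L.~Blanc-Centi \cite{BC} extended this to almost complex regions. Both proofs start from a strictly plurisubharmonic defining function and end with a statement of coarse geometry.

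\bigskip

Here we go in the opposite direction. We start from an abstract K\"ahler manifold, with no ambient space, no symmetry and no sign condition on the curvature, and we construct the defining function from hyperbolicity.

A connected K\"ahler manifold $(X,\omega)$ has {\em bounded geometry} if it is complete, with bounded sectional curvature and positive injectivity radius. Following M.~Gromov \cite{Gr}, the form $\omega$ is {\em $d$-bounded} if $\omega=d\lambda$ for a bounded smooth 1-form $\lambda$. The manifold is {\em hyperconvex} if it carries a negative smooth strictly plurisubharmonic function which tends to $0$ at infinity. Our main result is:

\begin{theo}\label{TH1}
Let $(X,\omega)$ be a K\"ahler manifold of bounded geometry. The following conditions are equivalent:
\begin{itemize}
\item[(i)] there is a bounded smooth 1-form $\lambda$ such that $d\lambda(v,Jv)\ge|v|^2$ for every tangent vector $v$;
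\item[(ii)] there are a smooth exhaustion function $\psi$ and a constant $C$ such that
$$|d\psi|\le C,\qquad C^{-1}\omega\le dd^c\psi\le C\omega.$$
\end{itemize}
In particular, if $\omega$ is $d$-bounded, then $X$ is a hyperconvex Stein manifold.
\end{theo}

Thus, in bounded geometry, Gromov's condition implies the condition of Donnelly and Fefferman \cite{DF} for an equivalent metric, with a potential which is moreover proper.

The next theorem is a converse to the results of \cite{BB,BC} in the integrable case. Its two topological hypotheses, exactness and Definition \ref{def:usc}, hold for instance when $X$ is uniformly contractible.

\begin{theo}\label{TH2}
Let $(X,\omega)$ be a K\"ahler manifold of bounded geometry, hyperbolic in the sense of Gromov. Assume that $\omega$ is exact and that $X$ is uniformly simply connected near infinity. Then $X$ is a hyperconvex Stein manifold. Moreover, every continuous function on the Gromov boundary $\partial_GX$ has a continuous extension to $X\cup\partial_GX$ which is strictly plurisubharmonic in $X$.
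\end{theo}

So $\partial_GX$ is $B$-regular in the sense of N.~Sibony \cite{Si2}, like a strictly pseudoconvex boundary. By a theorem of H.~Wu, a complete simply connected K\"ahler manifold of non-positive curvature is Stein (see \cite{GW}). The proof uses the convexity of the distance, which is lost under a bi-Lipschitz change of metric. In negative curvature the conclusion survives:

\begin{cor}\label{cor:Wu}
Let $X$ be a K\"ahler manifold of bounded geometry which is bi-Lipschitz homeomorphic to a complete simply connected Riemannian manifold of sectional curvature at most $-1$. Then $X$ is Stein, and all the conclusions of Theorem \ref{TH2} hold.
\end{cor}

The known consequences of $d$-boundedness mostly concern $L^2$ forms. They include Gromov's vanishing theorem \cite{Gr} and the theorem of B.-Y.~Chen and J.~Wu \cite{CW} that the Bergman space has infinite dimension. For convex domains, A.~Zimmer \cite{Zi} derived subelliptic estimates from Gromov hyperbolicity. Universal covers of projective manifolds are holomorphically convex when the fundamental group is linear \cite{EKPR}, but not in general \cite{OA1}. Those of K\"ahler hyperbolic manifolds are a special case of Theorem \ref{TH1}. In Corollary \ref{cor:Wu} one cannot ask that $X$ be a bounded domain \cite{OA2}.

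\bigskip

The proof tests positivity against positive $(n-1,n-1)$-forms by means of a Monge--Amp\`ere equation, as I.~Chiose \cite{Ch} and D.~Popovici \cite{Po} did on compact manifolds. The bounded primitive controls the solutions, through integrations by parts modelled on those of Z.~B\l ocki \cite{Bl}. This method usually yields a singular function, whose singularities are removed by induction on compact subvarieties \cite{DP}. No such induction is available here. The point is a quantitative substitute for it: positivity down to the scale $e^{-L}$ costs an oscillation of order $\sqrt L$, whereas regularization over $L$ logarithmic scales loses only the fraction $1/L$ of the oscillation.

\bigskip

Section 2 fixes the metric notions and the local tools. Theorem \ref{TH1} is proved in Section 3. Section 4 contains the proofs of Theorem \ref{TH2} and Corollary \ref{cor:Wu}, some further consequences, and examples concerning the hypotheses.

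\section{Hyperbolicity and bounded geometry}
\subsection{Hyperbolic spaces}
A metric space $(X,d)$ is {\em hyperbolic in the sense of Gromov} if, for some $\delta\ge0$ and all $x,y,z,t\in X$,
\begin{equation}\label{eqn:hyp}
d(x,y)+d(z,t)\le\max[d(x,z)+d(y,t),\,d(x,t)+d(y,z)]+2\delta.
\end{equation}
Among geodesic spaces this property is invariant under quasi-isometries.

Suppose that $X$ is also proper and geodesic. Fix $o\in X$, set $r=d(o,\cdot)$, and let $d_\tau$ be the length metric with density $e^{-\tau r}$. For small $\tau>0$, the completion of $(X,d_\tau)$ is the Gromov compactification $X\cup\partial_GX$ (\cite{CDP}, Chapter 11).

\begin{defi}\label{def:usc}
The space $X$ is {\em uniformly simply connected near infinity} if for every $R$ there are $R'\ge R$ and a compact set $K$ such that, for $x\notin K$, every loop in $B(x,R)$ is contractible in $B(x,R')$.
\end{defi}

\subsection{Charts and weights}\label{sec:charts}
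Let $(X,\omega)$ be a K\"ahler manifold of bounded geometry and complex dimension $n$. The letters $c,C$ denote positive constants which may change from line to line. Functions are integrated against $\omega^n$.

By Shi's smoothing theorem, $\omega$ is uniformly equivalent to a K\"ahler metric $\omega'$ whose curvature has bounded covariant derivatives of all orders. The injectivity radius of $\omega'$ is still positive, and $\omega'$ has uniform holomorphic charts (see \cite{WY} and \cite{TY}, Proposition 1.2). Taking a fine net $(x_j)$ and rescaling the charts, we obtain holomorphic coordinates
$$z_j:U_j(4)\to\B(4)\subset\C^n,\qquad z_j(x_j)=0,\qquad U_j(t)=\{|z_j|<t\},$$
with the following properties:
\begin{itemize}
\item the sets $U_j(1)$ cover $X$;
\item each $U_j(4)$ has diameter at most $1$ and meets at most $C$ of the others;
\item in these charts $\omega'$ is uniformly equivalent to the Euclidean form, and its derivatives of each order are uniformly bounded.
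\end{itemize}
We fix a partition of unity $(\chi_j)$ subordinate to $(U_j(2))$, with uniformly bounded derivatives. For $x\in U_j(2)$, let $B_j(x,\sigma)$ be the coordinate ball of centre $x$ and radius $\sigma$. There is $\kappa\ge1$ such that
\begin{equation}\label{eqn:balls}
B(x,\sigma/\kappa)\subset B_j(x,\sigma)\subset B(x,\kappa\sigma)\qquad(\sigma\le1).
\end{equation}

Balls have at most exponential volume growth, so we can choose $h$ such that $\sum_ke^{-hd(x,x_k)}\le C$ for all $x$. Set $e_k=e^{2h}\sum_i e^{-hd(x_i,x_k)}\chi_i$.

\begin{defi}
The {\em weight} associated with a bounded sequence $a=(a_k)$ of non-negative numbers is the function $w[a]=\sum_ka_ke_k$.
\end{defi}

We have $e_k\ge1$ on $U_k(4)$, $\sum_ke_k\le C$ and $\int e_k\le C$. Moreover $e_k$ tends to $0$ at infinity, and its derivatives of order $m$ in the charts are bounded by $C_me_k$. Hence, for $a\in\ell^s$ with $1\le s<\infty$, the weight $w=w[a]$ tends to $0$ at infinity and satisfies
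\begin{equation}\label{eqn:weight}
w\ge a_j\ \text{ on }U_j(4),\qquad|\nabla^mw|\le C_mw,\qquad\sum_j\Big(\sup_{U_j(4)}w\Big)^s\le C^s\|a\|_s^s.
\end{equation}
In particular, $w$ varies by a bounded factor on each chart, and $\|w\|_{L^s}\le C\|a\|_s$.

\subsection{Plurisubharmonic functions in the charts}
For a real 1-form $\alpha$ we write $\alpha^c=-\alpha\circ J$, and $d^cu=(du)^c$. Then $0\le\alpha\wedge\alpha^c\le|\alpha|^2\omega$.

The first lemma bounds averages against concentrated measures.

\begin{lm}\label{lm:skoda}
Let $\epsilon\ge0$, and let $u\ge0$ be such that $-u$ is $\epsilon\omega$-plurisubharmonic on $U_j(4)$. Set $\bar u_j=\int_{U_j(4)}u$. If $\nu$ is a probability measure on $U_j(3)$ with $\nu\le e^{D}\omega^n$ and $D\ge1$, then
$$\int u\,d\nu\le CD\,(\bar u_j+\epsilon).$$
\end{lm}

\begin{proof}
We may assume $0<\bar u_j+\epsilon<\infty$. The function
$$v=\big(-u+C\epsilon(|z_j|^2-16)\big)/(\bar u_j+\epsilon)$$
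is plurisubharmonic and non-positive, with $L^1$ norm at most $C$. The uniform integrability theorem (\cite{Ho}, Theorem 4.4.5) gives $\int_{U_j(3)}e^{-cv}\le C$. By Jensen's inequality, $c\int(-v)\,d\nu\le D+\ln C$.
\end{proof}

Fix a smooth radial probability density $\vartheta$ with compact support in $\B(1)$, and put $\vartheta_\sigma(z)=\sigma^{-2n}\vartheta(z/\sigma)$. For $G$ plurisubharmonic on $X$ and $\sigma\le1$, we denote by $G_{j,\sigma}$ the convolution $G*\vartheta_\sigma$ computed in the chart $z_j$, on $U_j(2)$. As in \cite{BK}, we compare it with
$$M(x,\sigma)=\sup_{B(x,\sigma)}G,$$
which does not depend on a chart.

\begin{lm}\label{lm:compare}
Let $G\le0$ be plurisubharmonic, $x\in U_j(2)$ and $\sigma\le1/3$. Then
$$0\le M(x,3\kappa\sigma)-G_{j,\sigma}(x)\le C\big(M(x,3\kappa\sigma)-M(x,\sigma/\kappa)\big),$$
and the mean of $|G|$ on $B_j(x,\sigma)$ is at most $C|M(x,\sigma/\kappa)|$.
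\end{lm}

\begin{proof}
Let $v\ge0$ be superharmonic on $B_j(x,3\sigma)$. For $y\in B_j(x,\sigma)$ we have $B_j(x,\sigma)\subset B_j(y,2\sigma)\subset B_j(x,3\sigma)$. So the mean of $v$ on $B_j(x,\sigma)$ is at most $4^nv(y)$. Apply this to $v=M(x,3\kappa\sigma)-G$ and to $v=-G$, take the infimum over $y$, and use (\ref{eqn:balls}).
\end{proof}

\section{A plurisubharmonic exhaustion function}
If (ii) holds in Theorem \ref{TH1}, a multiple of $d^c\psi$ satisfies (i). This section proves the converse. Up to multiplying $\lambda$ by a constant, both conditions are unchanged when $\omega$ is replaced by a uniformly equivalent metric. We therefore assume that $\omega=\omega'$ and that (i) holds with $|\lambda|\le A$. By Stokes' formula, $X$ is not compact.

\subsection{Estimates for the Monge--Amp\`ere equation}
The form $\lambda$ is used only in the following Hardy inequality. What matters is that its constant does not depend on $S$.

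\begin{lm}\label{lm:hardy}
Let $S$ be a smooth closed positive $(n-1,n-1)$-form, and let $g\in W^{1,2}$ be real with compact support. Then
$$\int g^2\,\omega\wedge S\le4A^2\int dg\wedge d^cg\wedge S.$$
\end{lm}

\begin{proof}
The $(1,1)$-part of $d\lambda$ dominates $\omega$, so $\omega\wedge S\le d\lambda\wedge S$. The pairing $(\alpha,\beta)\mapsto\alpha\wedge\beta^c\wedge S$ is symmetric and non-negative, and $\lambda\wedge\lambda^c\le A^2\omega$. Stokes' formula and the Cauchy--Schwarz inequality give
$$\int g^2\omega\wedge S\le-2\int g\,dg\wedge\lambda\wedge S\le2A\Big(\int dg\wedge d^cg\wedge S\Big)^{1/2}\Big(\int g^2\omega\wedge S\Big)^{1/2}.\qedhere$$
\end{proof}

We shall use the following existence theorem.

\begin{theo}[\cite{CY}, Theorem 4.4; see also \cite{WY}]\label{CY}
Let $(X,\omega)$ be a complete K\"ahler manifold with uniform charts as in Subsection \ref{sec:charts}. Let $\beta>0$, and let $F$ be bounded together with its derivatives of all orders. Then there is a function $\varphi$, bounded together with its derivatives of all orders, such that
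$$\omega+dd^c\varphi>0,\qquad(\omega+dd^c\varphi)^n=e^{\beta\varphi+F}\omega^n.$$
\end{theo}

From now on we fix the exponents
$$q=1/8,\qquad p=n+q,\qquad P=p/q,\qquad P'=P/(P-1).$$
By (\ref{eqn:weight}), there is a constant $K\ge1$ such that $-dd^cw\le(K-1)w\,\omega$ for every weight $w$.

\begin{lm}\label{lm:MA}
Let $b$ be the weight of a finitely supported sequence, let $f_0\ge0$ be smooth with compact support, and set $f=f_0+2(Kb)^n$. For every small $\epsilon>0$ there is a smooth function $u\ge\max(0,b-\epsilon)$ such that $\Omega=\epsilon\omega-dd^cu$ is a K\"ahler form,
\begin{equation}\label{eqn:MA}
\Omega^n=e^{-\epsilon u}(\epsilon^n+f)\,\omega^n,
\end{equation}
and
\begin{equation}\label{eqn:energy}
\int u^{1+q}\,\omega\wedge\Omega^{n-1}+\int u^{p}\,\omega^n\le C\int u^qf\,\omega^n<\infty.
\end{equation}
The constant $C$ depends only on $n$ and $A$.
\end{lm}

\begin{proof}
Apply Theorem \ref{CY} with $\beta=\epsilon^2$ and $F=\ln(1+\epsilon^{-n}f)$, and set $u=-\epsilon\varphi$. This gives (\ref{eqn:MA}).

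We first check that $u$ tends to $0$ at infinity. Let $m$ be its upper limit at infinity, and choose a divergent sequence along which $u\to m$. In charts around these points, a subsequence of $(u,\omega)$ converges in $\mathcal C^2$ to a solution of (\ref{eqn:MA}) with $f=0$. This limit has an interior maximum equal to $m$. There $\Omega\ge\epsilon\omega$, whence $m\le0$. The same argument at a minimum shows that the lower limit is non-negative.

At a negative minimum of $u$ we would have $\Omega\le\epsilon\omega$, contrary to (\ref{eqn:MA}). Hence $u\ge0$. Suppose that $u-b+\epsilon$ takes a negative value. Then it has a negative minimum, at which $\epsilon<b$, $u<b$ and
$$\Omega\le\epsilon\omega-dd^cb\le Kb\,\omega.$$
This contradicts (\ref{eqn:MA}) as soon as $\epsilon\sup b\le\ln2$.

We turn to (\ref{eqn:energy}). Its right-hand side is finite since $u$ is bounded and $f$ is integrable. Let $t>0$ be a regular value of $u$, and set $v=\max(u-t,0)$. This function has compact support. For $s>1$ we have $v^{s/2}\in W^{1,2}$ and $v^{s-1}\in W^{1,1}$. So Lemma \ref{lm:hardy} and Stokes' formula give
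\begin{equation}\label{eqn:step}
\int v^s\omega\wedge S\le A^2s^2\int_{\{v>0\}}v^{s-2}du\wedge d^cu\wedge S=\frac{A^2s^2}{s-1}\int v^{s-1}(-dd^cu)\wedge S.
\end{equation}
Put $I_k=\int v^{q+k}\omega^k\wedge\Omega^{n-k}$. Take first $s=1+q$ and $S=\sum_{i=0}^{n-1}\Omega^i\wedge(\epsilon\omega)^{n-1-i}$. Then $S\ge\Omega^{n-1}$ and
$$(-dd^cu)\wedge S=\Omega^n-\epsilon^n\omega^n\le f\omega^n,$$
so $I_1\le C\int u^qf$. For $2\le k\le n$, take $s=q+k$ and $S=\omega^{k-1}\wedge\Omega^{n-k}$. Since $-dd^cu\le\Omega$, inequality (\ref{eqn:step}) gives $I_k\le CI_{k-1}$. We conclude by letting $t$ tend to $0$.
\end{proof}

\subsection{Positivity down to a given scale}
Let $L$ be a large parameter. Unless otherwise stated, {\em the constants $c,C$ do not depend on $L$}. For a plurisubharmonic function $G\le0$, define a sequence $G^*$ by
$$G^*_j=\sup_{U_j(2)}|G_{j,e^{-L}}|.$$

\begin{defi}
A form $T$ is {\em admissible} if it is a finite sum $\sum_jT_j$, where $T_j$ is a smooth positive $(n-1,n-1)$-form with compact support in $U_j(3)$ and
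$$T_j\wedge\omega\le e^{3nL}m_j\,\omega^n,\qquad m_j=\int T_j\wedge\omega.$$
\end{defi}

The admissible forms make up a convex cone. We first treat them one at a time.

\begin{lm}\label{lm:oneT}
Let $T$ be admissible, with $\sum_jm_j^{P'}=1$. There is a plurisubharmonic function $G\le0$ on $X$ such that
$$\|G^*\|_P\le CL^{2q},\qquad\int T\wedge dd^cG\ge cL^{-2q}.$$
\end{lm}

\begin{proof}
Set $\mu_j=m_j^{P'}$ and $a_j=\mu_j^{1/p}$. Then
\begin{equation}\label{eqn:exponents}
\sum_j\mu_j=1,\qquad a_j^{n+q}=\mu_j,\qquad a_j^qm_j=\mu_j.
\end{equation}
For the finitely many $j$ with $m_j>0$, let $\nu_j$ be the probability measure $T_j\wedge\omega/m_j$. We apply Lemma \ref{lm:MA} with
$$b=w[a],\qquad f_0\,\omega^n=\sum_ja_j^n\nu_j,$$
taking $\epsilon\le a_j/2$ for all these $j$. Thus $u\ge a_j/2$ on $U_j(4)$.

\smallskip
\noindent\textbullet\ First step: the size of $u$.

Let $N=\|u\|_{L^p}$. It is finite by (\ref{eqn:energy}), and $\|(\bar u_j)\|_p\le CN$. Lemma \ref{lm:skoda} gives
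\begin{equation}\label{eqn:nu}
\int u\,d\nu_j\le CL(\bar u_j+a_j).
\end{equation}
By Jensen's inequality, and H\"older's inequality with exponents $p/n$ and $p/q$,
$$\int u^qf\le CL^q\sum_ja_j^n(\bar u_j+a_j)^q+C\int u^qb^n\le CL^q(1+N)^q.$$
Together with (\ref{eqn:energy}), this gives $N^{n+q}\le CL^q(1+N)^q$. Therefore
\begin{equation}\label{eqn:size}
1+N\le CL,\qquad\int u^{1+q}\,\omega\wedge\Omega^{n-1}\le CL^{2q}.
\end{equation}

\smallskip
\noindent\textbullet\ Second step: the positivity of $\Omega$ along $T$.

We have $\omega\le(\mathrm{tr}_\Omega\,\omega)\,\Omega$, where $\mathrm{tr}_\Omega\,\omega=n\,\omega\wedge\Omega^{n-1}/\Omega^n$. Moreover $\Omega^n\ge e^{-\epsilon u}a_j^n\nu_j$ by (\ref{eqn:MA}). Identifying forms of top degree with their densities, we get
$$e^{-\epsilon u}\,\frac{a_j^n}{m_j}\,(T_j\wedge\omega)^2\le n\,(\omega\wedge\Omega^{n-1})\,(T_j\wedge\Omega).$$
Multiply by $u^{2q}=u^{1+q}u^{q-1}$, take square roots and integrate. With
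$$H_j=\int_{U_j(3)}u^{1+q}\,\omega\wedge\Omega^{n-1},\qquad D_j=\int u^{q-1}\,T_j\wedge\Omega,$$
the Cauchy--Schwarz inequality yields
$$a_j^nm_j\Big(\int u^qe^{-\epsilon u/2}d\nu_j\Big)^2\le nH_jD_j.$$
By (\ref{eqn:nu}) and (\ref{eqn:size}), $\int u\,d\nu_j$ stays bounded as $\epsilon\to0$. Hence $\int e^{-\epsilon u/2}d\nu_j\ge1/2$ for small $\epsilon$. Since $u\ge a_j/2$ on $U_j(4)$, the relations (\ref{eqn:exponents}) give $c\mu_j^2\le H_jD_j$. Summing the square roots, we find $c\le(\sum H_j)(\sum D_j)$. As $\sum H_j\le CL^{2q}$ by (\ref{eqn:size}), we obtain
\begin{equation}\label{eqn:pos}
\int u^{q-1}\,T\wedge\Omega\ge cL^{-2q}.
\end{equation}

\smallskip
\noindent\textbullet\ Third step: the limit $\epsilon\to0$.

The functions $-u$ are $\epsilon\omega$-plurisubharmonic and bounded in $L^p$. Along a subsequence they converge in $L^1_{loc}$ to a plurisubharmonic function $-U\le0$, with $\|U\|_{L^p}\le CL$. Set $G=-U^q$. This function is plurisubharmonic, and $-u^q\to G$ in $L^1_{loc}$.

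Near the support of $T$, the function $u$ is bounded below by a positive number independent of $\epsilon$, and
$$dd^c(-u^q)\ge q\,u^{q-1}(\Omega-\epsilon\omega).$$
So (\ref{eqn:pos}) gives $\int T\wedge dd^cG\ge cL^{-2q}$ in the limit. Finally, Jensen's inequality and Lemma \ref{lm:skoda}, applied to the convolution kernel, give $G_j^*\le(CL\,\bar U_j)^q$ for every $j$. Since $qP=p$,
$$\|G^*\|_P\le\big(CL\,\|U\|_{L^p}\big)^q\le CL^{2q}.\qedhere$$
\end{proof}

A convexity argument now gives one function for all admissible forms.

\begin{prop}\label{prop:allT}
There is a constant $C$ such that the following holds with $\Lambda=C\sqrt L$, for all large $L$. For every non-negative sequence $\alpha\in\ell^P$, there is a plurisubharmonic function $G\le0$ with $\|G^*\|_P\le\Lambda\|\alpha\|_P$ and
\begin{equation}\label{eqn:scalepos}
dd^cG_{j,\sigma}\ge c\,w[\alpha]\,\omega\quad\text{on }U_j(2),\qquad\text{for all $j$ and }e^{-L}\le\sigma\le1.
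\end{equation}
\end{prop}

\begin{proof}
We may assume $\|\alpha\|_P=1$. Write $w=w[\alpha]$. Let $\mathcal G$ be the set of plurisubharmonic functions $G\le0$ with $\|G^*\|_P\le\Lambda$. It is convex, and it is closed and bounded in $L^1_{loc}$. Hence it is compact.

For admissible $T$, H\"older's inequality and (\ref{eqn:weight}) give $\int w\,T\wedge\omega\le C\|(m_j)\|_{P'}$. Recall that $4q=1/2$. If the constant in $\Lambda$ is large enough, a multiple of the function of Lemma \ref{lm:oneT} therefore lies in the closed set
$$\mathcal G_T=\Big\{G\in\mathcal G:\ \int T\wedge(dd^cG-w\,\omega)\ge0\Big\}.$$

Let $T^1,\dots,T^k$ be admissible, and suppose that the sets $\mathcal G_{T^i}$ have no common point. The vectors $\big(\int T^i\wedge(dd^cG-w\omega)\big)_i$, for $G\in\mathcal G$, then form a compact convex subset of $\R^k$ disjoint from $[0,\infty)^k$. A separating hyperplane gives numbers $t_i\ge0$ such that $\mathcal G_T$ is empty for $T=\sum t_iT^i$, which is impossible. By compactness, some $G$ belongs to every $\mathcal G_T$.

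Let $x\in U_j(2)$, let $e^{-L}\le\sigma\le1$, and let $\Theta$ be a positive $(n-1,n-1)$-form with constant coefficients in the chart $z_j$. For large $L$, the form $T=\vartheta_\sigma(z_j-z_j(x))\,\Theta$ is admissible. As $\Theta$ is arbitrary, we get $dd^cG_{j,\sigma}\ge(w\,\omega)*\vartheta_\sigma\ge c\,w\,\omega$ at $x$.
\end{proof}

We need the size of $G$ and its positivity to be measured by the same weight. This is achieved by the iteration of Rubio de Francia \cite{RdF}.

\begin{prop}\label{prop:fixed}
There are a non-zero sequence $\alpha\ge0$ in $\ell^P$ and a plurisubharmonic function $G\le0$ which satisfy (\ref{eqn:scalepos}) and $G^*_j\le2\Lambda\alpha_j$ for all $j$.
\end{prop}

\begin{proof}
Start with any non-zero $\alpha^{(0)}\ge0$ in $\ell^P$. Given $\alpha^{(k)}$, let $G^{(k)}$ be provided by Proposition \ref{prop:allT}, and set $\alpha^{(k+1)}=(G^{(k)})^*/(2\Lambda)$. Then $\|\alpha^{(k)}\|_P\le2^{-k}\|\alpha^{(0)}\|_P$. Put $\alpha=\sum_k\alpha^{(k)}$ and $G=\sum_kG^{(k)}$. We have
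$$G_j^*\le2\Lambda\sum_k\alpha_j^{(k+1)}\le2\Lambda\alpha_j.$$
In particular $G$, which is a decreasing limit of plurisubharmonic functions, is not identically $-\infty$. The inequalities (\ref{eqn:scalepos}) add up, since $w[\alpha]$ is linear in $\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{TH1}}
Take $G$ and $\alpha$ as in Proposition \ref{prop:fixed}. The weight $w=w[\alpha]$ is positive and tends to $0$ at infinity. On $U_j(2)$, define
$$g_j=\frac4L\int_{e^{-L/2}}^{e^{-L/4}}G_{j,\sigma}\,\frac{d\sigma}\sigma.$$
These functions are smooth and non-positive, and $dd^cg_j\ge c\,w\,\omega$.

We claim that they almost agree on the overlaps. For $x\in U_j(2)$ and $t\ge\kappa e^{-L}$, we have by (\ref{eqn:balls}) and (\ref{eqn:weight})
\begin{equation}\label{eqn:Mbound}
0\ge M(x,t)\ge G_{j,e^{-L}}(x)\ge-2\Lambda\,w(x).
\end{equation}
For large $L$ this applies to every $t\ge e^{-L/2}/\kappa$. After a change of variable, the two terms in the following integral cancel except on two intervals of logarithmic length $\ln(3\kappa^2)$. Thus
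$$\int_{e^{-L/2}}^{e^{-L/4}}\big(M(x,3\kappa\sigma)-M(x,\sigma/\kappa)\big)\frac{d\sigma}\sigma\le2\Lambda\,w(x)\ln(3\kappa^2).$$
By Lemma \ref{lm:compare}, $g_j(x)$ lies within $C\Lambda w(x)/L$ of a number which does not depend on $j$. Since $\Lambda=C\sqrt L$, this gives
$$|g_j-g_k|\le\eta_j\quad\text{on }U_j(2)\cap U_k(2),\qquad\text{where }\eta_j=CL^{-1/2}w(x_j).$$
There is also a constant $K_1\ge1$, independent of $L$, such that $\eta_k\le K_1\eta_j$ whenever the two charts meet.

Choose a smooth function $\zeta\ge1$ on $\C^n$, equal to $1$ for $|z|\le1$ and to $2K_1+2$ for $|z|\ge3/2$. Set $\hat g_j=g_j-\eta_j\,\zeta(z_j)$. Then
$$dd^c\hat g_j\ge(c-CL^{-1/2})\,w\,\omega.$$
We now fix $L$ so large that this coefficient is positive. From here on the constants may depend on $L$.

If $x\in U_j(2)\cap U_k(1)$ and $|z_j(x)|\ge3/2$, then at $x$
\begin{equation}\label{eqn:drop}
\hat g_j+\eta_j\le g_k-2K_1\eta_j\le\hat g_k-\eta_k.
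\end{equation}
We glue the functions $\hat g_j$ by the regularized maximum (\cite{De}, I.5.18). Let $\theta$ be a smooth probability density supported in $[-1,1]$, and set
$$\rho(x)=\int\max_j\big(\hat g_j(x)+\eta_jt_j\big)\prod_j\theta(t_j)\,dt_j,$$
where $j$ runs over the indices such that $x\in U_j(2)$. By (\ref{eqn:drop}), the index $j$ can be omitted near the boundary of $U_j(2)$, so $\rho$ is smooth on $X$. Locally it is a convex non-decreasing function of the $\hat g_j$, whose partial derivatives add up to $1$. Hence
$$\rho\le0,\qquad dd^c\rho\ge c\,w\,\omega.$$

By (\ref{eqn:Mbound}) and the last assertion of Lemma \ref{lm:compare}, the functions $\hat g_j$ and their derivatives of order at most two are bounded by $Cw$. The second derivatives of the regularized maximum are bounded by $C/w$. Therefore
$$|\rho|+|d\rho|+|dd^c\rho|\le Cw.$$
On the other hand, $\rho$ is non-positive and its Euclidean Laplacian in the charts is at least $cw$. The mean value formula on $B_j(x,1)$ gives $\rho(x)\le-c\,w(x)$.

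So $-\rho$ is comparable to $w$, and $\psi=-\ln(-\rho)$ is an exhaustion function. Since
$$d\psi=\frac{d\rho}{|\rho|},\qquad dd^c\psi=\frac{dd^c\rho}{|\rho|}+d\psi\wedge d^c\psi,$$
it satisfies (ii). The function $\rho$ shows that $X$ is hyperconvex, and $X$ is Stein by Grauert's theorem (\cite{Ho}, Theorem 5.2.10).\qed

\section{Gromov hyperbolic K\"ahler manifolds}
In this section $\omega$ is again the given metric.

\subsection{Bounded primitives}
The link between hyperbolicity and bounded primitives goes back to Gromov \cite{Gr}. We prove the version that we need.

\begin{lm}\label{lm:primitive}
Under the hypotheses of Theorem \ref{TH2}, the form $\omega$ is $d$-bounded.
\end{lm}

\begin{proof}
Write $\omega=d\lambda_0$, and denote length by $\ell$. We first show that
\begin{equation}\label{eqn:loops}
\Big|\int_\gamma\lambda_0\Big|\le C\,\ell(\gamma)
\end{equation}
for every piecewise smooth loop $\gamma$. Let $\delta$ be as in (\ref{eqn:hyp}), and set $s=2\delta+1$.

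\smallskip
\noindent\textbullet\ First case: $\ell(\gamma)\le4s$.

A very short loop bounds a cone of area at most $C\ell(\gamma)^2$ in a chart, and Stokes' formula gives (\ref{eqn:loops}). For the other loops it suffices to bound the integral by a constant. Take $R'$ and $K$ as in Definition \ref{def:usc}, for $R=4s$. The bound is clear for loops which meet $K$.

Suppose that the integrals tend to infinity along loops $\gamma_i$ based at points $y_i\notin K$. By the Cheeger--Gromov compactness theorem, a subsequence of $(X,y_i)$ converges to a pointed manifold $(Y,y)$. So there are almost isometric embeddings $F_i:B(y,R'+2)\to X$ whose images contain $B(y_i,R'+1)$. The loops $F_i^{-1}\gamma_i$, parametrized with constant speed, subconverge uniformly. From some rank $i_0$ on, they are joined to $F_{i_0}^{-1}\gamma_{i_0}$ by annuli of bounded area. This last loop bounds a Lipschitz disc in $B(y,R'+2)$. Applying $F_i$, we see that the loops $\gamma_i$ bound discs of bounded area. This contradicts Stokes' formula.

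\smallskip
\noindent\textbullet\ Second case: $\ell(\gamma)>4s$.

Let $m$ be a point of $\gamma$ farthest from $o$, and let $x,y$ be the ends of the subarc of length $2s$ centred at $m$. By (\ref{eqn:hyp}),
$$d(x,y)+d(m,o)\le s+d(m,o)+2\delta,$$
so $d(x,y)\le2s-1$. Replace this subarc by a minimizing geodesic. The length drops by at least $1$, and by the first case the integral changes by at most $C$. After at most $\ell(\gamma)$ such steps we are in the first case. This proves (\ref{eqn:loops}).

\smallskip
Now let $g(x)$ be the infimum of $C\ell(\gamma)+\int_\gamma\lambda_0$ over the paths from $o$ to $x$. It is finite by (\ref{eqn:loops}). For every path $\gamma$ from $x$ to $y$,
$$\Big|g(y)-g(x)-\int_\gamma\lambda_0\Big|\le C\ell(\gamma).$$
Thus $g$ is locally Lipschitz, and $|\lambda_0-dg|\le C$ almost everywhere. Local convolutions and a partition of unity give a smooth function $\tilde g$ with $|\lambda_0-d\tilde g|\le C+1$. We take $\lambda=\lambda_0-d\tilde g$.
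\end{proof}

\subsection{Proof of Theorem \ref{TH2}}
By Lemma \ref{lm:primitive} and Theorem \ref{TH1}, the manifold $X$ is Stein and hyperconvex, and it carries a function $\psi$ as in (ii). Choose $\tau>0$ such that $d_\tau$ defines the Gromov compactification. Since $\psi\le C+Cr$, for small $t>0$ the function $\rho_t=-e^{-t\psi}$ satisfies
\begin{equation}\label{eqn:rhot}
dd^c\rho_t=te^{-t\psi}\big(dd^c\psi-t\,d\psi\wedge d^c\psi\big)\ge c\,e^{-t\psi}\omega\ge c\,e^{-\tau r}\omega.
\end{equation}
It extends continuously by $0$ to $\partial_GX$.

Let $g$ be a $d_\tau$-Lipschitz function on $\partial_GX$, and extend it to a Lipschitz function on $X\cup\partial_GX$. Its oscillation on a ball $B(x,1)$ is at most $Ce^{-\tau r(x)}$. Hence $\tilde g=\sum_jg(x_j)\chi_j$ satisfies
$$|\tilde g-g|+|dd^c\tilde g|\le Ce^{-\tau r}.$$
By (\ref{eqn:rhot}), adding a large multiple of $\rho_t$ to $\tilde g$ gives a plurisubharmonic function $E(g)$. It is continuous on $X\cup\partial_GX$ and equals $g$ on $\partial_GX$. By the maximum principle, $E(g)\le\|g\|$, where $\|g\|=\sup_{\partial_GX}|g|$.

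Any continuous function on $\partial_GX$ is a sum $\sum g_k$ of Lipschitz functions with $\sum\|g_k\|<\infty$. The series
$$\rho_t+\sum_k\max\big(E(g_k),-\|g_k\|\big)$$
converges uniformly and gives the required extension.\qed

\medskip
Extending the function $-d_\tau(\xi,\cdot)$, we see that every $\xi\in\partial_GX$ is a plurisubharmonic peak point.

\begin{proof}[Proof of Corollary \ref{cor:Wu}]
The model manifold is Gromov hyperbolic, and it is contractible, as are all its balls. So $X$ is Gromov hyperbolic and $\omega$ is exact. Moreover every ball $B(x,R)$ of $X$ is contractible in $B(x,CR)$. Theorem \ref{TH2} applies.
\end{proof}

\subsection{Invariant metrics and topology}

\begin{cor}
Let $(X,\omega)$ satisfy the equivalent conditions of Theorem \ref{TH1}. Then:
\begin{itemize}
\item the Kobayashi metric of $X$ is uniformly equivalent to $\omega$, and the Bergman metric is complete;
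\item $X$ has the homotopy type of a CW-complex of dimension at most $n$;
\item if $X$ is contractible and $n\ge3$, then $X$ is diffeomorphic to $\R^{2n}$.
\end{itemize}
\end{cor}

\begin{proof}
The charts give the upper bound for the Kobayashi metric. For the lower bound we follow \cite{Si1}. Let $x\in U_j(1)$, and put $z=z_j-z_j(x)$. By (\ref{eqn:rhot}), the function $v=\exp(-e^{-t(\psi-\psi(x))})-1$ is plurisubharmonic with values in $(-1,0)$. It satisfies $dd^cv\ge c\,\omega$ on $B_j(x,1)$, uniformly in $x$.

Let $\chi$ be a fixed cut-off function supported in the unit ball and equal to $1$ near $0$. For large $C$, the function $\Psi=\chi(z)\ln|z|+Cv$ is negative and plurisubharmonic on $X$. If $F$ is a holomorphic disc with $F(0)=x$, the Schwarz lemma gives $\Psi(F(\zeta))\le\ln|\zeta|$. Hence $|(z\circ F)'(0)|\le e^C$, which is the lower bound. Hyperconvex manifolds are Bergman complete by \cite{Chen}.

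A strictly plurisubharmonic Morse exhaustion has indices at most $n$, whence the second point. Its regular sublevel sets are regular neighbourhoods of complexes of codimension at least $n$. If $X$ is contractible and $n\ge3$, their complements are connected and simply connected by general position. So $X$ is simply connected at infinity, and Stallings' theorem \cite{St} gives the third point.
\end{proof}

In particular, under the hypotheses of Theorem \ref{TH2} the Kobayashi distance is complete and Gromov hyperbolic, with boundary $\partial_GX$.

\subsection{On the hypotheses}
The bound on the injectivity radius cannot be dropped from Theorem \ref{TH1}. Let $n\ge2$, and divide the Siegel domain $\{\mathrm{Im}\,z_n>|z'|^2\}$ by a lattice of Heisenberg translations. The metric $-dd^c\ln(\mathrm{Im}\,z_n-|z'|^2)$ is complete and $d$-bounded on the quotient, with constant holomorphic curvature. But the quotient has two ends, so it is not Stein.

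Neither topological hypothesis can be dropped from Theorem \ref{TH2}. The product of the Poincar\'e disc with $\mathbb P^1$ satisfies every assumption except exactness, and it is not Stein. The flat cylinder $\C/\mathbb Z$ satisfies every assumption except Definition \ref{def:usc}, and it is not hyperconvex.

Finally, the proof uses the integrability of $J$, since $\Omega$ must be both closed and of type $(1,1)$. We make no claim in the almost complex case.

\end{document}
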